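\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\bt}{\mathbf t}
\DeclareMathOperator{\Bx}{Box}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title[An explicit exponent in Ratner's theorem]{An explicit exponent in Ratner's equidistribution theorem for $\SL(3,\R)$}
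\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an orbit segment of length $T$ of a root subgroup in $\SL(3,\R)/\SL(3,\Z)$ is equidistributed with error $O(W^{-\kappa})$ for every $\kappa<1/54$, where $W\le T^{1/2}$ is an explicit Diophantine quantity. For points of generic Diophantine type the error is $T^{-1/108+o(1)}$. The error is also bounded below by a power of $W$, so the Diophantine condition is necessary. The exponent $\kappa$ cannot exceed $1$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Ratner's theorem and the rate of equidistribution}
The long-term behavior of unipotent orbits is described by a theorem of Ratner \cite{Ratner}.

\begin{thm}
Let $\Gamma$ be a lattice in a Lie group $G$, and let $\{u(r)\}$ be a one-parameter unipotent subgroup. Every orbit $\{u(r)x\}$ in $G/\Gamma$ is equidistributed with respect to the invariant probability measure on a closed orbit of a subgroup of $G$.
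\end{thm}

The theorem carries no rate. Polynomial rates are known for nilmanifolds \cite{GT} and for expanding horospheres \cite{KM}. For $\SL(2,\R)\ltimes\R^2$, Str\"ombergsson \cite{Str} obtained an explicit exponent by means of Kloosterman sums. For non-horospherical flows in semisimple groups, polynomial rates were found by Lindenstrauss, Mohammadi and Wang \cite{LMW}, following \cite{LM}, and by L.~Yang \cite{Yang}. Further cases are treated in \cite{LMWY,Lin,LMY}. See also \cite{BH} for random walks and \cite{Xing} for polynomial trajectories. To our knowledge, these works on semisimple groups do not state a numerical exponent.

Yang's theorem concerns $G=\SL(3,\R)$, $X=G/\SL(3,\Z)$ and $u(r)=I+rE_{23}$, which is also our setting. We regard $X$ as the space of unimodular lattices and write $\mu_G$ for its invariant probability measure. Put
\[
a(t)=\diag(1,e^{t/2},e^{-t/2}),\qquad a_0(t)=\diag(e^{t/3},e^{-t/6},e^{-t/6}).
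\]
Let $X_\varpi$ be the set of lattices $x$ such that neither $x$ nor its dual $x^*$ has a nonzero vector of norm less than $\varpi$. By \cite[Theorem 1.3]{Yang}, there is $\eta>0$ such that $\{a(t)u(r)x_0:|r|\le1/2\}$ is equidistributed with error $O(e^{-\eta t})$, provided that
\begin{equation}\label{eq:yang}
a_0(\ell)x_0\in X_{e^{-(1/3-10^{-5})|\ell|}}\quad\text{whenever } 0.99t\le|\ell|\le1.01t .
\end{equation}
(The term $10^{-5}$ is absent from \cite{Yang}. The corrected form \eqref{eq:yang} is recorded in \cite[Proposition 1]{DJ}.) The constants of \cite[\S5]{Yang} lead to a value of $\eta$ below $\exp(-10^{46})$. We give a different proof, which yields an explicit exponent and the full range of the Diophantine condition.

\subsection{Notation}
\begin{enumerate}
\item $[L]=[-L/2,L/2]$, and $|S|$ is the cardinality of a finite set $S$. A number is \emph{dyadic} if it is an integral power of $2$. The symbols $O$, $\ll$, $\asymp$ have their usual meaning.
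\item Lattice vectors are measured in the supremum norm. For a triple $b$ of positive numbers, $\Bx(b)=\{v\in\R^3:|v_i|\le b_i\}$. A lattice \emph{meets} a box if it has a nonzero vector in it.
\item $\hgt(x)\ge1$ is the least $K$ with $x\in X_{1/K}$.
\item $d(S)=\diag(1,S,S^{-1})=a(2\log S)$.
\item $x^\vee$ is $x^*$ with its second and third coordinates exchanged. The involution $x\mapsto x^\vee$ commutes with $a(t)$ and conjugates $u(r)$ and $a_0(t)$ to their inverses.
\item Test functions $f$ on $X$ are smooth with bounded derivatives. We write $\|f\|_{C^6}$ for the sum of the supremum norms of the Lie derivatives of order at most $6$.
\end{enumerate}

\subsection{Main results}
For $x\in X$ and $T\ge1$ define
\begin{equation}\label{eq:W}
W(x,T)=\min_{0\ne v\in x\cup x^\vee}\max(1,|v_1|)\,|v|_T,
\qquad |v|_T=\max(|v_1|,|v_2|,T|v_3|).
\end{equation}
Note that $|v|_T\asymp\max_{r\in[T]}\|u(r)v\|$. Thus $W$ is small when a vector or a dual vector stays short along the whole orbit segment. Minkowski's theorem, applied to $\Bx(1,T^{1/2},T^{-1/2})$, gives $W(x,T)\le T^{1/2}$.

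\begin{thm}\label{thm:main}
Let $0<\kappa<1/54$. For every $x\in X$, $T\ge1$ and test function $f$,
\[
\left|\frac1T\int_{[T]}f(u(r)x)\dd r-\int f\dd\mu_G\right|\ll_\kappa W(x,T)^{-\kappa}\|f\|_{C^6}.
\]
\end{thm}

In the language of \cite{Yang} this reads as follows.

\begin{thm}\label{thm:translate}
Let $0<\kappa<1/54$, $0<\theta\le1/3$, $t>0$, $x_0\in X$, and $\varpi=e^{-(1/3-\theta)t}$. Then
\[
\left|\int_{[1]}f(a(t)u(r)x_0)\dd r-\int f\dd\mu_G\right|\ll_\kappa e^{-\eta t}\|f\|_{C^6}
\]
holds
\begin{enumerate}
\item with $\eta=\kappa\theta$, if $a_0(t)x_0$ and $a_0(-t)x_0$ lie in $X_\varpi$;
\item with $\eta=3\kappa\theta/2$, if $a_0(\ell)x_0\in X_\varpi$ for all $|\ell|\le t$.
\end{enumerate}
\end{thm}

In particular, if $\hgt(a_0(\ell)x_0)=e^{o(|\ell|)}$, then every $\eta<1/108$ is admissible for large $t$.

\begin{proof}[Proof assuming Theorem \ref{thm:main}]
Take $x=a(t)x_0$ and $T=e^t$. Let $0\ne v\in x_0\cup x_0^\vee$, $p=|v_1|$ and $q=\max(|v_2|,|v_3|)$. Then $|a(t)v|_T=\max(p,T^{1/2}q)$. The hypothesis gives $\max(e^{\ell/3}p,e^{-\ell/6}q)\ge\varpi$ for the stated values of $\ell$. With $\ell=-t$ we get $|a(t)v|_T\ge T^\theta$, which proves (1).

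For (2), put $p'=\max(1,p)$. We need $p'|a(t)v|_T\gg T^{3\theta/2}$, and this is clear if $p'\ge T^\theta/2$. Otherwise choose $\ell\in[-t,0]$ with $e^{\ell/3}p'=\varpi/2$. Then $q\ge\varpi^{3/2}(2p')^{-1/2}$, so $p'T^{1/2}q\gg T^{3\theta/2}$.
\end{proof}

The next statement, proved in \S\ref{sec:proof}, shows that no condition weaker than $W\ge T^c$ can give a polynomial rate. It also limits the exponent.

\begin{prop}\label{prop:lower}
\textup{(1)} If $W=W(x,T)\ge1$, there is a nonzero $f\in C_c^\infty(X)$ for which the error in Theorem \ref{thm:main} is $\gg W^{-42}\|f\|_{C^6}$.

\textup{(2)} The estimate of Theorem \ref{thm:main} is false for every $\kappa>1$.
\end{prop}

\begin{remark}
The best exponent therefore lies in $[1/54,1]$. It is natural to ask whether every $\kappa<1$ is admissible. For $W\asymp T^{1/2}$ this would be square-root cancellation. We can neither prove nor disprove it.
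\end{remark}

The applications in \cite{Yang} to lines and curves now come with explicit rates. Put $a_1(t)=a(t)a_0(t)$, $n(r,s)=I+rE_{23}+sE_{13}$ and $z(s)=I+sE_{12}$. Let $\langle\cdot\rangle$ be the distance to $\Z$.

\begin{cor}\label{cor:line}
Suppose that $\max(\langle qw_1\rangle,\langle qw_2\rangle)\gg q^{-\omega}$ for all integers $q\ge1$, where $1/2\le\omega<2$. Then for $0<\eta<\frac{2-\omega}{108(1+\omega)}$ and $t>0$,
\[
\left|\int_{[1]}f\bigl(a_1(t)n(r,w_1r+w_2)\Z^3\bigr)\dd r-\int f\dd\mu_G\right|\ll_{w,\omega,\eta}e^{-\eta t}\|f\|_{C^6}.
\]
\end{cor}

\begin{proof}[Proof assuming Theorem \ref{thm:main}]
The argument of $f$ is $z(w_1)u(Tr)x$, where $T=e^t$ and $x=a_1(t)z(-w_1)n(0,w_2)\Z^3$. It suffices to show that $W(x,T)\gg T^{\vartheta-o(1)}$ for $\vartheta=\frac{2-\omega}{2(1+\omega)}$. The vectors of $x$ and $x^\vee$ are, respectively,
\begin{gather*}
\bigl(T^{1/3}(k_0-w_1k_1+w_2k_2),\,T^{1/3}k_1,\,T^{-2/3}k_2\bigr),\\
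\bigl(T^{-1/3}q,\,T^{2/3}(p_2-qw_2),\,T^{-1/3}(p_1+qw_1)\bigr),
\end{gather*}
with integer parameters. If $k=(k_1,k_2)=0$ or $q=0$, the product in \eqref{eq:W} is at least $T^{2/3}$.

For $q\ge1$, the product is $\gg\max(T^{-1/2}q^{3/2},T^{1/2}q^{1/2-\omega})\ge T^\vartheta$. For $k\ne0$, it is at least $T^{1/3}$, which is enough if $\omega\ge1$. If $\omega<1$, Khintchine's transference principle gives $\langle w_1k_1-w_2k_2\rangle\gg\|k\|^{-\omega^*}$ for every $\omega^*>2\omega/(1-\omega)$. The product is then $\gg T^{1/3+1/(3\omega^*)}$. This exponent tends to $(1+\omega)/(6\omega)$, which is at least $\vartheta$ because $(2\omega-1)^2\ge0$.
\end{proof}

\begin{remark}
The range in \cite{Yang} is $\omega\le0.6$. Kleinbock, de Saxc\'e, Shah and P.~Yang \cite{KSSY} proved equidistribution without a rate for Diophantine exponent below $2$. They also showed that it fails above $2$.
\end{remark}

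\begin{cor}\label{cor:curve}
Let $\psi$ be a smooth real function on a neighborhood of $[1]$ whose second derivative does not vanish. Then for $t>0$,
\[
\left|\int_{[1]}f\bigl(a_1(t)n(r,\psi(r))\Z^3\bigr)\dd r-\int f\dd\mu_G\right|\ll_\psi e^{-t/240}\|f\|_{C^6}.
\]
\end{cor}

\begin{proof}[Proof assuming Theorem \ref{thm:main}]
As in \cite{Yang}, we replace short arcs by tangent segments. Let $t$ be large, and put $\tau=e^{-t/240}$, $T=(e^t\tau)^{1/2}=\tau^{-119.5}$ and $V=\tau^{-55}$. By Taylor's formula, the arc over $r+[e^{-t}T]$ is within $O(\tau)$ of $z(\psi'(r))u([T])x_r$, where
\[
x_r=a_1(t)z(-\psi'(r))n(r,\psi(r))\Z^3 .
\]
Taking $\kappa=1/55$, we need only show that $W(x_r,T)\ge V$ outside a set of $r$ of measure $O(\tau)$.

If $W(x_r,T)<V$, there are $0\ne v\in x_r\cup x_r^\vee$ and a dyadic $A\in[1,2V^{1/2}]$ with $|v_1|\le A$ and $|v_2|,T|v_3|\le2V/A$. For suitable integers $k_i$, the vector $v$ is one of
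\begin{align*}
&(e^{t/3}F,\,-e^{t/3}F'/\psi'',\,e^{-2t/3}k_2), &&F=k_0-k_1\psi'+k_2(\psi-r\psi'),\\
&(e^{-t/3}k_2,\,-e^{2t/3}F,\,e^{-t/3}F'), &&F=k_0+k_1r+k_2\psi .
\end{align*}
In both cases we obtain $|F(r)|<\Delta$, $|F'(r)|<K$ and $0<\|(k_1,k_2)\|<Q$, with $\Delta\ll\tau^{50}$, $Q\ge1$ and $\Delta KQ\ll V^2/T=\tau^{9.5}$. For each of the curves $(-\psi',\psi-r\psi')$ and $(r,\psi)$, the first two derivatives are independent. For such a curve, \cite[Theorem 1.4]{BKM} bounds the measure of the set of $r$ admitting a solution by $O(\Delta^{1/3}+(\Delta KQ)^{1/9})$. Summing over the $O(t)$ values of $A$ gives $O(\tau)$.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

We use two standard facts from the geometry of numbers \cite{Cas}.
\begin{itemize}
\item[(G1)] If a symmetric convex body $K\subset\R^k$ contains $k$ independent vectors of a lattice $\Lambda$, then $|K\cap\Lambda|\ll\vol(K)/\operatorname{covol}(\Lambda)$.
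\item[(G2)] If $x^*$ does not meet $\Bx(b)$, then $x$ contains three independent vectors $v$ with $|v_j|\ll1/b_j$ for all $j$.
\end{itemize}

Let $\vol$ also denote the Haar measure of $G$ that induces $\mu_G$. A \emph{pattern} is a $3\times3$ array $\bt=(t_{ij})$ with $0<t_{ij}\le1$, $t_{ii}=1$ and $t_{ij}t_{jk}\le t_{ik}$. Put
\[
B_C(\bt)=\{g\in G:|(g-I)_{ij}|\le Ct_{ij}\},\qquad B(\bt)=B_{1/2}(\bt),\qquad|\bt|=\prod_{i,j}t_{ij}.
\]
Products of two elements of $B_C(\bt)$, and inverses, lie in $B_{C'}(\bt)$, where $C'$ depends only on $C$ and tends to $0$ with $C$. Moreover $\vol B_C(\bt)\asymp_C|\bt|$. This follows from the fact that $\vol(E)$ is proportional to the Lebesgue measure of $\{sg:1\le s\le2,\ g\in E\}\subset\R^9$.

We write $B(\rho_1,\rho_2)$ for $B(\bt)$ when $t_{21}=t_{31}=\rho_1$, $t_{12}=t_{13}=\rho_2$ and $t_{23}=t_{32}=1$. We put $B(\rho)=B(\rho,\rho)$, and use the same conventions for $B_C$. For a finite measure $\mu$ on $X$ and a bounded Borel set $B\subset G$, define the \emph{pair count}
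\[
\cP_\mu(B)=\iint|\{g\in B:gx=x'\}|\dd\mu(x)\dd\mu(x'),\qquad\cP_\mu(\rho)=\cP_\mu(B(\rho)).
\]

\begin{lemma}\label{lm:compare}
Let $\bt,\bt'$ be patterns with $t_{ij}\le t'_{ij}$, and let $\mu=\mu_1+\dots+\mu_k$. Then
\[
\cP_\mu(B_C(\bt'))\ll_C\frac{|\bt'|}{|\bt|}\,k\sum_{i=1}^k\cP_{\mu_i}(B(\bt)).
\]
\end{lemma}

\begin{proof}
Choose an absolute $c>0$ such that $B=B_c(\bt)$ satisfies $B^{-1}B\subset B(\bt)$. Put $\phi_\mu(y)=\int|\{g\in B:gx=y\}|\dd\mu(x)$. By unfolding,
\[
\int\phi_\mu(hy)\phi_\mu(y)\dd\mu_G(y)=\iint\sum_{g':\,g'x=x'}\int_B1_B(hgg'^{-1})\dd g\dd\mu(x)\dd\mu(x').
\]
Taking $h=I$ gives $\|\phi_\mu\|_2^2\le\vol(B)\cP_\mu(B(\bt))$, and likewise for each $\mu_i$. Integrating over $h\in B'=BB_C(\bt')B^{-1}$ gives
\[
\vol(B)^2\cP_\mu(B_C(\bt'))\le\vol(B')\|\phi_\mu\|_2^2 .
\]
Finally, $\vol(B')\ll_C|\bt'|$ and $\|\phi_\mu\|_2^2\le k\sum\|\phi_{\mu_i}\|_2^2$.
\end{proof}

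\begin{lemma}\label{lm:mult}
The set $\{g\in B(1):gx=x'\}$ has $O(\hgt(x)^4)$ elements. It is empty unless $\hgt(x')\asymp\hgt(x)$.
\end{lemma}

\begin{proof}
If it is nonempty, $x$ and $x'$ have comparable successive minima $\lambda_1\le\lambda_2\le\lambda_3$. In reduced bases, $g$ becomes an integer matrix with $(i,j)$ entry $O(\lambda_j/\lambda_i)$. There are $O((\lambda_3/\lambda_1)^2)$ such matrices, and $\lambda_3,\lambda_1^{-1}\ll\hgt(x)$.
\end{proof}

\subsection{Outline of the proof}
We follow the general plan of \cite{LM,LMW,Yang}: a closing lemma, an increase of dimension, and the spectral gap, the last used in the spirit of Venkatesh \cite{Ven}. No result of \cite{LM,LMW,Yang} is assumed.

Dimension is measured in the four directions transversal to the block diagonal group $\mathrm{GL}(2,\R)\subset G$. In \cite{Yang} it is raised to almost $4$ in a great many small steps. We stop at dimension $2$. By the maximal estimate of \S\ref{sec:spectral}, this is exactly the critical value, so one further gain is enough.

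The closing lemma in \S\ref{sec:initial} shows that certain commutators vanish, an idea familiar from \cite{BL}. Its input is the non-divergence estimate of \S\ref{sec:nondiv}. In \S\ref{sec:improve} we reach dimension $2$ by an inequality of Margulis function type \cite{EMM,LM}.

The further gain is an incidence estimate for curves in the flag variety, proved in \S\S\ref{sec:model}--\ref{sec:kakeya}. The use of a Kakeya-type model in this problem is due to Yang. Our count of curves that meet two given curves is modeled on the Kakeya arguments of Bourgain \cite{Bou}, Schlag \cite{Sch} and Sogge \cite{Sog}. The narrow case corresponds to planiness in the sense of \cite{KLT}, and is handled by a projective invariant of three curves.

\section{From the spectral gap to a maximal estimate}\label{sec:spectral}

The group $G$ contains $\SL(2,\R)\ltimes\R^2$ with $u(r)$ in the first factor. By Moore's ergodicity theorem, $\R^2$ has no nonzero invariant vector in $L^2_0(X)$. In such a representation, the matrix coefficients of $\SL(2,\R)$ between unit $\mathrm{SO}(2)$-eigenvectors are $O(\Xi)$, where $\Xi$ is the Harish-Chandra function \cite[Ch.~V, \S3.3]{HT}. Summing over $\mathrm{SO}(2)$-types, we get
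\begin{equation}\label{eq:decay}
|\langle u(s)\phi,\phi\rangle|\ll\frac{\log(2+|s|)}{1+|s|}\|\phi\|_{C^1}^2\qquad\text{if }\int\phi\dd\mu_G=0 .
\end{equation}

Fix a smooth probability density $\chi$ with support in $(0,1)$. Let $R\ge2$ and $\delta=1/R$. Let $\bt_\delta$ be the pattern with $t_{13}=t_{21}=t_{23}=\delta$ and all other entries $1$. For a test function $f$ put
\begin{equation}\label{eq:F}
F(y)=\int f(u(Rr)d(R)y)\chi(r)\dd r,\qquad F^*(y)=\sup_{h\in B_C(\bt_\delta)}|F(hy)|.
\end{equation}

\begin{prop}\label{prop:maximal}
If $\int f\dd\mu_G=0$, then $\|F^*\|_2^2\ll_C\delta(\log R)^2\|f\|_{C^6}^2$.
\end{prop}

\begin{proof}
Let $Y_1,\dots,Y_8$ be the basis of $\mathfrak{sl}(3,\R)$ formed by the $t_{ij}E_{ij}$, $i\ne j$, and two fixed diagonal matrices. Its structure constants are bounded. In the chart $s\mapsto\exp(\sum s_jY_j)$ on a small fixed cube, the vector fields $Y_j$ therefore form a frame with uniformly bounded derivatives and inverse, and Haar measure is $\asymp\delta^3\dd s$. Sobolev's inequality in $\R^8$ gives
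\[
F^*(y)^2\ll\delta^{-3}\sum_{\mathcal D}\int_{B_{C'}(\bt_\delta)}|\mathcal DF(hy)|^2\dd h,
\]
where $\mathcal D$ runs over monomials of degree at most $5$ in the $Y_j$. Hence $\|F^*\|_2^2\ll\sum\|\mathcal DF\|_2^2$.

The map $\Ad(d(R))$ sends the off-diagonal $Y_j$ to $RE_{23}$, $E_{21}$, $E_{13}$, $R^{-1}E_{31}$, $R^{-1}E_{12}$ and $R^{-2}E_{32}$. It follows that
\[
\Ad(u(Rr)d(R))Y_j=q_j(r)RE_{23}+Z_j(r),
\]
where $q_j$ and $Z_j$ are polynomials with bounded coefficients. Under the integral in \eqref{eq:F}, $RE_{23}$ acts as $\partial/\partial r$, so we can integrate by parts. Thus $\mathcal DF$ is a sum of $O(1)$ functions $\int\phi(u(Rr)d(R)y)\chi_1(r)\dd r$. Here $\phi$ is a derivative of $f$ of order at most $5$, and $\chi_1$ is bounded and supported in $[0,1]$. Each $\phi$ has mean zero, so \eqref{eq:decay} bounds the squared $L^2$ norm of each term by $O(R^{-1}(\log R)^2\|f\|_{C^6}^2)$.
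\end{proof}

\section{Quantitative non-divergence}\label{sec:nondiv}

We need an estimate whose main term is the volume of the box.

\begin{prop}\label{prop:nondiv}
Let $W=W(x,T)\ge8$, $b_1\le W^{1/3}$ and $b_2\ge1/W$. The proportion of $r\in[T]$ for which $u(r)x$ meets $\Bx(b)$ is
\[
\ll b_2\Bigl(b_1b_3+\frac{b_3}{W^{1/2}}+\frac{(1+b_1)\log W}{W}\Bigr).
\]
\end{prop}

\begin{proof}
Put $V=W/(1+b_1)$, so that $V>b_1$. We may assume $b_2\le V/2$. Suppose $v\in x$ is primitive and $u(r)v\in\Bx(b)$ for some $r\in[T]$. Then $|v|_T\ge V$ and $|v_2|\le(V+T|v_3|)/2$. Hence $T|v_3|\ge V$ and $|v_2|\le T|v_3|$. Such a vector accounts for a proportion at most $2b_2/(T|v_3|)$ of the times.

For $\beta=2^{-j}b_3\ge V/T$, $j\ge0$, let $p_\beta$ be the proportion of times accounted for by vectors with $\beta/2<|v_3|\le\beta$. These vectors lie in $K_\beta=\Bx(b_1,T\beta,\beta)$. We sum $p_\beta$ according to the rank of $x\cap K_\beta$.

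In rank $1$ we have $p_\beta\ll b_2/(T\beta)$, with sum $O(b_2/V)$. In rank $3$, (G1) gives $p_\beta\ll b_1b_2\beta$, with sum $O(b_1b_2b_3)$.

The boxes $K_\beta$ are nested, so all sets of rank $2$ span the same plane $w^\perp$, with $w\in x^*$ primitive. Put $N=\max(T|w_2|,|w_3|)$. The projection of $x\cap w^\perp$ along the $i$th axis has covolume $|w_i|$ if $w_i\ne0$. So (G1) gives
\begin{equation}\label{eq:plane}
p_\beta\ll b_2\min\bigl(\beta/|w_1|,\ b_1/N\bigr).
\end{equation}

\textbf{Case 1:} $|w_1|\ge\max(1,N)$. Then $|w_1|\ge W^{1/2}$, and the sum is $O(b_2b_3W^{-1/2})$.

\textbf{Case 2:} $1\le|w_1|<N$. Then $|w_1|N\ge W$, so $p_\beta\ll b_2(b_1\beta/W)^{1/2}$. The sum is $O(b_2(b_1b_3+1/W))$.

\textbf{Case 3:} $|w_1|<1$. Then $N\ge W$. At a time $r$ counted by $p_\beta$ we have
\[
w_1v_1+w_2(v_2+rv_3)+(w_3-rw_2)v_3=0,
\]
so $|w_3-rw_2|\le2(|w_1|b_1+|w_2|b_2)/\beta$. The proportion of $r\in[T]$ with $|w_3-rw_2|\le s$ is $O(s/N)$. Together with \eqref{eq:plane}, this gives
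\[
p_\beta\ll\frac{b_2}{T\beta}+\min\Bigl(b_2\xi,\ \frac{b_1b_2}W,\ \frac{b_1}{\xi W}\Bigr),\qquad\xi=\frac\beta{|w_1|},
\]
where the minimum is $0$ if $w_1=0$. Use its three entries for $\xi<1/W$, for $1/W\le\xi\le W$ and for $\xi>W$, respectively. The sum is $O(b_2(1+b_1)W^{-1}\log W)$.
\end{proof}

\section{List of constants}

Until the proof of Theorem \ref{thm:main} is complete, we fix $x$, $T$ and an integer $n\ge1$. Implied constants may depend on $n$. We may assume that $W=W(x,T)$ is large. Recall that $T\ge W^2$.
\begin{enumerate}
\item $Z=W^{2/3}$, and $R$ is the largest dyadic number not exceeding $W^{2/9}$.
\item $\delta=1/R$ and $\epsilon=\delta^{1/12}\asymp W^{-1/54}$.
\item $\ell$ is a real number with $e^{|\ell|}\le R$, and $\Theta=e^{|\ell|/3}W^{-1/3}\log W\ll W^{-1/4}$.
\item For $1\le S\le Z$, the measure $\mu_S=\mu_S^\ell$ is the image of normalized Lebesgue measure on $[T]$ under $r\mapsto a_0(\ell)d(S)^{-1}u(r)x$.
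\item $A\lessapprox B$ means $A\ll(\log W)^{O(1)}B$.
\end{enumerate}

\section{Initial dimension control}\label{sec:initial}

Let $c_1\ll1$, $c_2\ge W^{-2/3}$ and $c_3\ll W^{1/6}$. Apply Proposition \ref{prop:nondiv} to $x$ and $x^\vee$ with
$b=(c_1e^{\mp\ell/3},\,c_2Se^{\pm\ell/6},\,c_3S^{-1}e^{\pm\ell/6})$. This gives
\begin{equation}\label{eq:boxes}
\mu_S\{y:y\text{ or }y^\vee\text{ meets }\Bx(c)\}\ll c_1c_2c_3+c_2\Theta .
\end{equation}
In particular, $\mu_S\{\hgt\ge K\}\ll K^{-3}$ for $1\le K\le W^{1/8}$. By Lemma \ref{lm:mult} and the convergence of $\sum K^4K^{-6}$ over dyadic $K\ge1$,
\begin{equation}\label{eq:unit}
\cP_\sigma(1)\ll1\quad\text{if $\sigma\le\mu_S$ is supported on }\{\hgt\le W^{1/8}\}.
\end{equation}

\subsection{A closing lemma}
\begin{defn}
Let $1\le L\le\rho^{-1/2}$ and $c=(\rho L^{1/2},L,L^{1/2})$. A lattice $y$ is \emph{$(\rho,L)$-good} if neither $y$ nor $y^\vee$ meets $C_0\Bx(Ac_1,c_2/A,c_3/A)$ for any dyadic $A\in[1,1/c_1]$. Here $C_0$ is a large absolute constant.
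\end{defn}

\begin{lemma}\label{lm:closing}
If $y$ is $(\rho,L)$-good, then the set
$\mathcal G=\{\gamma\in B(\rho)u([2L]):\gamma y=y\}$
has $O(\log^2(2L))$ elements.
\end{lemma}

\begin{proof}
Put $c'=(c_1,c_3,c_2)$, so that $y^*$ does not meet $C_0\Bx(c')$. We have
\begin{equation}\label{eq:array}
(c_ic'_j)=\begin{bmatrix}\rho^2L&\rho L&\rho L^{3/2}\\ \rho L^{3/2}&L^{3/2}&L^2\\ \rho L&L&L^{3/2}\end{bmatrix}.
\end{equation}
The implied constants in this proof do not depend on $C_0$.

\textbf{Step 1: the elements of $\mathcal G$ commute.} Let $\gamma=gu(r)$ and $\gamma'=hu(r')$ lie in $\mathcal G$, with $g,h\in B(\rho)$. Then $M=\gamma\gamma'^{-1}-\gamma'^{-1}\gamma$ maps $y$ into itself, and
\[
M=gh^{-1}+(r-r')gE_{23}h^{-1}-u(-r')h^{-1}gu(r).
\]
The $(1,1)$ entries of $gh^{-1}$ and $h^{-1}g$ differ by $O(\rho^2)$, so $M_{11}\ll\rho^2L$. The other entries of the first row and column are $O(\rho L)$. Also $M_{23}\ll L^2$, and the remaining entries are $O(L)$. Thus $M_{ij}\ll c_ic'_j$.

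By (G2), $y$ has three independent vectors with $|v_j|\ll1/c_j'$. Their images under $M$ lie in $y\cap C_0\Bx(c)=\{0\}$. Hence $M=0$.

\textbf{Step 2: if $N=\gamma-\gamma'$ is nilpotent, then $N=0$.} Since $N$ has trace zero, its entries are bounded by a constant times those of
\[
\begin{bmatrix}1&\rho&\rho L\\ \rho&1&L\\ \rho&1&1\end{bmatrix}.
\]
Suppose $N\ne0$. One of $N$ and $N^2$ has rank one, and so equals $vw^{\mathsf T}$ with nonzero $v\in y$ and $w\in y^*$. In both cases, comparison with \eqref{eq:array} shows that
\[
v_1w_1\ll1,\qquad v_iw_j\ll c_ic'_j\quad\text{for }(i,j)\ne(1,1).
\]
As $y$ is good, there are $i,j$ with $|v_i|>C_0c_i$ and $|w_j|>C_0c'_j$. This forces $i=j=1$.

Suppose $|v_1|\le|w_1|$. Then $c_1\le|v_1|\ll1$, so $|v_1|\asymp Ac_1$ for a dyadic $A\in[1,1/c_1]$. For $i=2,3$ we get $v_i\ll c_ic_1/|w_1|\ll c_i/A$. This contradicts goodness. If $|w_1|\le|v_1|$, the same argument applies to $w$.

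\textbf{Step 3: counting.} Triangularize $\mathcal G$ simultaneously over $\mathbb C$, and let $\chi_1,\chi_2,\chi_3$ be the diagonal entries. By Step 2, they determine $\gamma\in\mathcal G$. The points $(\log|\chi_i(\gamma)|)_i$ lie in a plane, within $O(\log 2L)$ of the origin. If the points of $\gamma$ and $\gamma'$ are within distance $1$, the characteristic polynomial of $\gamma^{-1}\gamma'$ has bounded integer coefficients. Given $\gamma$, this leaves $O(1)$ choices for $(\chi_i(\gamma'))_i$, and hence for $\gamma'$.
\end{proof}

\subsection{Initial dimension bound}
\begin{prop}\label{prop:initial}
There is a measure $\sigma_0\le\mu_Z$ of mass $1-O(W^{-1/4})$ such that
$\cP_{\sigma_0}(\rho)\lessapprox\rho Z\Theta$ for $1/Z\le\rho\le1$.
\end{prop}

\begin{proof}
Let $\rho\in[1/Z,Z^{-1/2}]$ and $L\in[1,\rho^{-1/2}]$ be dyadic. The boxes in the definition of goodness satisfy the hypotheses of \eqref{eq:boxes}. Summing over $A$ gives
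\begin{equation}\label{eq:bad}
\mu_Z\{y\text{ is not $(\rho,L)$-good}\}\ll\rho L^2+L\Theta .
\end{equation}
Let $\sigma_0$ be the restriction of $\mu_Z$ to the lattices of height at most $W^{1/8}$ that are $(\rho,1)$-good for all these $\rho$. The mass removed is $O(W^{-1/3}+\Theta\log W)=O(W^{-1/4})$. Since $Z\Theta\ge Z^{1/2}$, the claim for $\rho\gg Z^{-1/2}$ follows from \eqref{eq:unit}. So it suffices to treat the dyadic $\rho$ above.

Fix such a $\rho$. Let $\sigma_{0,L}$ be the restriction of $\sigma_0$ to the lattices for which $L$ is the largest dyadic value in $[1,\rho^{-1/2}]$ making them $(\rho,L)$-good. Its mass is $O(\rho L^2+L\Theta)$. This is \eqref{eq:bad} for $2L$ if $2L\le\rho^{-1/2}$, and is trivial otherwise.

The measure $\mu_Z$ is the normalized length measure on an orbit segment $u([T_0])y_0$, where $T_0=T/Z^2\ge L$. Cut $[T_0]$ into $O(T_0/L)$ intervals of length at most $L$. Lemma \ref{lm:compare} gives
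\[
\cP_{\sigma_{0,L}}(\rho)\ll\frac1L\int\!\!\int_{[2L]}|\{g\in B(\rho):gu(r)y=y\}|\dd r\dd\sigma_{0,L}(y).
\]
A given $\gamma$ lies in $B(\rho)u(r)$ for a set of $r$ of measure $O(1)$. By Lemma \ref{lm:closing}, the inner integral is $\lessapprox1$. Hence $\cP_{\sigma_{0,L}}(\rho)\lessapprox\rho L+\Theta$. Summing over $L$ with Lemma \ref{lm:compare}, we obtain
$\cP_{\sigma_0}(\rho)\lessapprox\rho^{1/2}+\Theta\le2\rho Z\Theta$.
\end{proof}

\section{Dimension improvement}\label{sec:improve}

\begin{lemma}\label{lm:step}
Let $D\ge2$, let $\sigma$ be a finite measure on $X$, and put $\sigma'=\int_0^1(d(D)u(r))_*\sigma\dd r$. For $\rho\le1/D$,
\[
\cP_{\sigma'}(\rho)\ll\frac{\rho\log D}D\sup_{\rho/D\le\rho'\le\rho D}\frac{\cP_\sigma(\rho')}{\rho'} .
\]
\end{lemma}

\begin{proof}
Take the pattern of $B(\rho)$ and replace $t_{32}$ by $D^{-2}$. The result $\bt$ is a pattern, since $\rho^2\le D^{-2}$. By Lemma \ref{lm:compare},
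\[
\cP_{\sigma'}(\rho)\ll D^2\cP_{\sigma'}(B(\bt))=D^2\iint\sum_{g:\,gy=y'}p(g)\dd\sigma(y)\dd\sigma(y').
\]
Here $p(g)$ is the measure of the set of $(r,r')\in[0,1]^2$ for which $h=u(r')gu(-r)$ lies in $d(D)^{-1}B(\bt)d(D)$. For such a pair, $h\in B(\rho D)$, so $g\in B_C(\rho D)$ with $C$ absolute. Moreover,
\[
|g_{13}-rg_{12}|\le\rho/D,\quad|g_{21}+r'g_{31}|\le\rho/D,\quad|h_{23}|\le D^{-2},\quad h_{22},h_{33}\ge1/2 .
\]
Let $\rho'=\max(\rho/D,|g_{12}|,|g_{13}|,|g_{21}|,|g_{31}|)$. The first two inequalities confine one of $r,r'$ to a set of measure $O(\rho/(D\rho'))$. Next,
\[
h_{23}=(g_{23}-rg_{22})+r'h_{33}=(g_{23}+r'g_{33})-rh_{22},
\]
where $h_{33}$ does not depend on $r'$, and $h_{22}$ does not depend on $r$. So the other variable is confined to an interval of length $O(D^{-2})$. Thus $D^2p(g)\ll\rho/(D\rho')$. Now sum over dyadic ranges of $\rho'$, using Lemma \ref{lm:compare} to remove the constant $C$.
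\end{proof}

\begin{prop}\label{prop:dim2}
There is a measure $\sigma\le\mu_R^0$ of mass $1-O(W^{-1/5})$ such that, for all dyadic $\rho_1,\rho_2\in[\delta,1]$,
\[
\cP_\sigma(B(\rho_1,\rho_2))\lessapprox W^{1/n}\bigl(\rho_1\rho_2+\epsilon^6\max(\rho_1,\rho_2)\bigr).
\]
\end{prop}

\begin{proof}
First fix $\ell$. Let $D=(Z/R)^{1/n}$ and $S_j=ZD^{-j}$, so that $D^2\le W^{1/n}$ and $S_n=R$. Start with $\sigma_0$ from Proposition \ref{prop:initial}. For $0\le j<n$, let $\sigma_{j+1}$ be the minimum of the measures $\sigma_j'$ and $\mu_{S_{j+1}}$, restricted to $\{\hgt\le W^{1/8}\}$. The measures $(\mu_{S_j})'$ and $\mu_{S_{j+1}}$ differ by $O(Z^2/T)$ in total variation. So each step loses mass $O(W^{-3/8})$.

We claim that
\[
\cP_{\sigma_j}(\rho)\lessapprox D^2(\rho^2+\rho S_j\Theta)\qquad(1/S_j\le\rho\le1).
\]
For $j=0$ this is Proposition \ref{prop:initial}. The inductive step follows from Lemma \ref{lm:step} if $\rho\le1/D$, and from \eqref{eq:unit} if $\rho>1/D$.

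Put $\sigma^\ell=a_0(-\ell)_*\sigma_n\le\mu_R^0$. Given $\rho_1,\rho_2$, take $e^\ell=\rho_1/\rho_2$ and $\rho=(\rho_1\rho_2)^{1/2}$. Then $a_0(\ell)$ conjugates $B(\rho_1,\rho_2)$ to $B(\rho)$, so $\cP_{\sigma^\ell}(B(\rho_1,\rho_2))=\cP_{\sigma_n}(\rho)$. Also
\[
\rho R\Theta\lessapprox\rho e^{|\ell|/2}RW^{-1/3}\ll\epsilon^6\max(\rho_1,\rho_2).
\]
Only $O(\log W)$ values of $\ell$ occur. We take for $\sigma$ the minimum of the corresponding measures $\sigma^\ell$.
\end{proof}

\section{A Kakeya-type model in the flag variety}\label{sec:model}

We represent points of the projective plane by Euclidean unit vectors, and let $\dist$ be the sine of the angle. On pairs we use the maximum of the two distances.

\begin{defn}
A \emph{chain} is a pair $y=(p,l)$ of points within $10^{-3}$ of $[e_1]$. The set of chains is denoted by $\cC$. A \emph{flag} is a pair $z=(\xi,\zeta)$ with $\xi\cdot\zeta=0$. We write $y\sim z$ if $|l\cdot\xi|\le\delta$ and $|\zeta\cdot p|\le\delta$.
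\end{defn}

The flags incident to a chain form a $\delta$-tube in the three-dimensional flag variety. A matrix $g$ acts on $p,\xi$ directly, and on $l,\zeta$ through $g^{-\mathsf T}$. This action preserves
\[
Q(y,y')=1-\frac{(l\cdot p')(l'\cdot p)}{(l\cdot p)(l'\cdot p')}.
\]

For each chain $y$ choose, smoothly in $y$, a matrix near $I$ that moves $y$ to $([e_1],[e_1])$. We call the resulting coordinates the \emph{frame of $y$}. In this frame, another chain is $y'=([1:P],[1:\Lambda])$ with small $P,\Lambda\in\R^2$. We have $|P|\asymp\dist(p,p')$ and $|\Lambda|\asymp\dist(l,l')$.

A flag $z\sim y$ lies within $O(\delta)$ of $([0:m],[0:m^\perp])$, where $m\in\R^2$ is a unit vector and $m^\perp$ is its rotation by a right angle. We fix such an $m$ and call it the \emph{position} of $z$ on $y$. If also $y'\sim z$, then
\begin{equation}\label{eq:coords}
P=\alpha'm+O(\delta),\qquad\Lambda=\beta'm^\perp+O(\delta),
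\end{equation}
where $\alpha'=P\cdot m$ and $\beta'=\Lambda\cdot m^\perp$. We record three consequences. Here $\cS$ is any $\delta$-separated set of flags.
\begin{itemize}
\item[(K1)] At most $O(1+s/\delta)$ flags of $\cS$ incident to $y$ have position in a given arc of length $s$.
\item[(K2)] At most $O(1/(\delta+\dist(y,y')))$ flags of $\cS$ are incident to both $y$ and $y'$. Indeed, \eqref{eq:coords} confines $m$ to $O(1)$ arcs of length $O(\delta/\dist(y,y'))$.
\item[(K3)] If $y,y'\sim z$, then $|Q(y,y')|\asymp|\Lambda\cdot P|\ll\delta(\delta+\dist(y,y'))$.
\end{itemize}

For the rest of this section fix $\epsilon^2\le\alpha\le\beta\le1$, and recall that $\delta=\epsilon^{12}$. Call $y'$ a \emph{neighbor} of $y$ if $\alpha/2<\dist(p,p')\le\alpha$ and $\beta/2<\dist(l,l')\le\beta$.

\begin{defn}
A \emph{configuration} is a tuple $(y,z_1,z_2,y_1,y_2)$ with the following properties. For $i=1,2$, the chain $y_i$ is a neighbor of $y$, and $y,y_i\sim z_i$. The positions $m_i$ of $z_i$ on $y$ satisfy $|m_1^\perp\cdot m_2|\ge\epsilon$.

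Let $\alpha_i,\beta_i$ be the coefficients in \eqref{eq:coords} for $y_i$ and $z_i$. Then $|\alpha_i|\asymp\alpha$ and $|\beta_i|\asymp\beta$. Put $\Delta=\alpha_1\beta_2-\alpha_2\beta_1$. The configuration is \emph{broad} if $|\Delta|>\epsilon^5\alpha\beta$, and \emph{narrow} otherwise.
\end{defn}

\begin{lemma}\label{lm:broad}
Fix $y_1,y_2$ and a flag $z_0$. Consider the chains $y=(p,l)\sim z_0$ that occur in a broad configuration $(y,z_1,z_2,y_1,y_2)$ for which the position $m_0$ of $z_0$ satisfies $|m_0^\perp\cdot m_i|\ge\epsilon$, $i=1,2$. Their points $p$ lie in $O(1)$ balls of radius $\epsilon^6$.
\end{lemma}

\begin{proof}
Fix one such configuration, work in the frame of $y$, and put $s_i=m_0^\perp\cdot m_i$. Let $y'$ be another of the chains considered, and write it as in \eqref{eq:coords} with $m=m_0$. Then $\alpha',\beta'\ll\beta$. By (K3), $Q(y',y_i)\ll\delta\beta$. Since $l'\cdot p'$ and $l_i\cdot p_i$ equal $1+O(\delta\beta)$ in these coordinates, this says that
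\[
(1+s_i\alpha_i\beta')(1-s_i\beta_i\alpha')=1+O(\delta\beta).
\]
Dividing by $s_i$, we get
\[
\alpha_i(1-s_i\beta_i\alpha')\beta'-\beta_i\alpha'\ll\delta\beta/\epsilon\qquad(i=1,2).
\]
Multiply the first relation by $\alpha_2(1-s_2\beta_2\alpha')$ and the second by $\alpha_1(1-s_1\beta_1\alpha')$, and subtract. With $c=\beta_1\beta_2(s_2\alpha_2-s_1\alpha_1)$, the result is
\[
\alpha'(\Delta+c\alpha')\ll\epsilon^{11}\alpha\beta\le\epsilon^6|\Delta|.
\]
If $|c\alpha'|\le|\Delta|/2$, then $\alpha'\ll\epsilon^6$. Otherwise $\alpha'+\Delta/c\ll\epsilon^6$. As $P=\alpha'm_0+O(\delta)$, the lemma follows.
\end{proof}

The next lemma uses the curvature of the tubes. Its analogue for straight lines fails inside a plane.

\begin{lemma}\label{lm:narrow}
Fix $y_1,y_2,z_1$. For the chains $y=(p,l)$ that occur in a narrow configuration $(y,z_1,z_2,y_1,y_2)$, the points $p$ lie in $O(1)$ balls of radius $\epsilon^4/\beta$.
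\end{lemma}

\begin{proof}
We use the invariant
\[
\Upsilon(y)=\frac{(l\cdot p_1)(l_1\cdot p_2)(l_2\cdot p)}{(l\cdot p)(l_1\cdot p_1)(l_2\cdot p_2)}.
\]
For a narrow configuration put $s=m_1^\perp\cdot m_2$ and $h=\Upsilon(y)-1$. Computing in the frame of $y$, we find
\[
h=s\alpha_2\beta_1+O(\delta\beta),\qquad
Q(y_1,y_2)=s\Delta+s^2\alpha_1\alpha_2\beta_1\beta_2+O(\delta\beta).
\]
Since $\delta\le\epsilon^5|s|\alpha$, it follows that $|h|\asymp|s|\alpha\beta$ and
\[
h^2-Q(y_1,y_2)\ll|s\Delta|+\delta\beta\ll\epsilon^5|h| .
\]
So $h$ is within $O(\epsilon^5)$ of one of the two complex square roots of $Q(y_1,y_2)$. These roots do not depend on $y$.

Suppose $y$ and $y'$ correspond to the same root. In the frame of $y$, write $y'$ as in \eqref{eq:coords} with $m=m_1$. Then $l'\cdot p_1$ and $l'\cdot p'$ equal $1+O(\delta\beta)$, so
\[
\Upsilon(y')/\Upsilon(y)=1-s\beta_2\alpha'+O(\delta\beta).
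\]
The left side is $1+O(\epsilon^5)$. Hence $\dist(p,p')\ll|\alpha'|+\delta\ll\epsilon^4/\beta$.
\end{proof}

\section{The incidence estimate}\label{sec:kakeya}

\begin{prop}\label{prop:kakeya}
Let $\nu$ be a finite measure on $\cC$ such that, for all dyadic $\alpha,\beta\in[\delta,1]$,
\begin{equation}\label{eq:frostman}
(\nu\times\nu)\{\dist(p,p')\le\alpha,\ \dist(l,l')\le\beta\}\le A\bigl(\alpha\beta+\epsilon^6\max(\alpha,\beta)\bigr).
\end{equation}
Let $\cS$ be a $\delta$-separated set of at most $N\delta^{-2}$ flags, where $N\ge1$. Then
\[
\cI:=\delta\sum_{z\in\cS}\nu\{y:y\sim z\}\lessapprox\epsilon\,(AN)^{1/2}.
\]
\end{prop}

The Cauchy--Schwarz inequality gives this bound without the factor $\epsilon$.

\begin{proof}
Normalize $A=1$, so that $\nu(\cC)\le2$. At the cost of a factor $O(\log W)$, we restrict $\nu$ to the chains incident to between $\lambda/\delta$ and $2\lambda/\delta$ flags of $\cS$, for one value of $\lambda$. Then $\cI\asymp\lambda\nu(\cC)\ll\lambda$. Put
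\[
M=\cI/N,\qquad E=\cI/N^{1/2},\qquad\text{so that}\quad\cI M=E^2,\quad E\le\cI\ll\lambda .
\]
We must show that $E\lessapprox\epsilon$. We may assume $E\ge\epsilon(\log W)^C$ for a large constant $C$. The logarithmic factors below do not depend on $C$. We measure sets of incidences $(y,z)$ by $\nu$ times $\delta$ times counting measure, so that the total mass is $\cI$.

\textbf{Step 1: refining the incidences.} Write $\underline d(y,y')=\min(\dist(p,p'),\dist(l,l'))$. Decompose both distances dyadically, down to the scale $\delta$. By (K2) and \eqref{eq:frostman}, for $\epsilon^6\le\tau\le1$,
\[
\delta\sum_{z\in\cS}(\nu\times\nu)\{y,y'\sim z,\ \underline d(y,y')\le\tau\}\ll\delta\tau(\log W)^2 .
\]
Call an incidence $(y,z)$ \emph{regular} if, for all dyadic $\tau\in[\epsilon^6,1]$,
\[
\nu\{y'\sim z:\underline d(y,y')\le\tau\}\le\delta\tau(\log W)^4/\cI .
\]
By Markov's inequality, the other incidences have mass at most $\cI/4$. For every $z\in\cS$ and every ball $\mathcal B$ of radius $\tau\in[\epsilon^6,\epsilon^2]$, the definition gives
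\begin{equation}\label{eq:regular}
\nu\{y:(y,z)\text{ is regular},\ p\in\mathcal B\}\lessapprox\delta\tau/\cI .
\end{equation}
The flags with $\nu\{y'\sim z\}<\delta M/4$ also carry mass at most $\cI/4$. Discard them, together with the irregular incidences.

For a remaining $(y,z)$, the chains $y'\sim z$ with $\underline d(y,y')\le\epsilon^2$ have measure $\lessapprox\delta\epsilon^2/\cI$. By our assumption on $E$, this is less than $\delta M/8$. We pigeonhole the two distances, first for each incidence and then over the incidences. This gives dyadic $\alpha,\beta\ge\epsilon^2$ and a set $J$ of regular incidences, of mass $\gtrapprox\cI$, such that
\[
\nu\{y'\sim z:y'\text{ is a neighbor of }y\}\gtrapprox\delta M\qquad\text{for }(y,z)\in J .
\]
The setting is symmetric under exchanging $p$ with $l$ and $\xi$ with $\zeta$, so we may assume $\alpha\le\beta$. Finally, discard the chains that have fewer than half the average number of incidences in $J$. What remains is a set of chains of measure $\gtrapprox\cI/\lambda$, each with $\gtrapprox\lambda/\delta$ incidences in $J$.

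\textbf{Step 2: many configurations.} From now on we measure tuples by $\nu$ in each chain and by counting measure in each flag. By (K1), a condition $|m^\perp\cdot m'|\ge\epsilon$ with $m'$ given excludes $O(\epsilon/\delta)$ flags on a chain. This is a small fraction of its incidences in $J$. So the configurations with $(y,z_1),(y,z_2)\in J$ have measure
\[
\gtrapprox\frac\cI\lambda\Bigl(\frac\lambda\delta\Bigr)^2(\delta M)^2=\cI\lambda M^2 .
\]
The same lower bound holds for the narrow ones or for the broad ones. In every configuration $\dist(y_1,y_2)\le2\beta$. By \eqref{eq:frostman}, the pairs $(y_1,y_2)$ that occur have measure $O(\beta^2)$.

\textbf{Step 3: the narrow case.} Choose $(y_1,y_2)$, then $z_1\sim y_1$, then $y$, and then $z_2$. We bound the measure of the possible $y$ by Lemma \ref{lm:narrow} and \eqref{eq:regular}, and the number of $z_2$ by (K2). This gives
\[
\cI\lambda M^2\lessapprox\beta^2\cdot\frac\lambda\delta\cdot\frac{\delta\epsilon^4}{\beta\cI}\cdot\frac1\beta=\frac{\lambda\epsilon^4}\cI .
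\]
Thus $E^4\lessapprox\epsilon^4$.

\textbf{Step 4: the broad case.} Add to each broad configuration a flag $z_0$ with $(y,z_0)\in J$ and $|m_0^\perp\cdot m_i|\ge\epsilon$ for $i=1,2$. There are $\gtrapprox\lambda/\delta$ choices. Now choose $(y_1,y_2)$, then $z_0\in\cS$, then $y$, and then $z_1,z_2$. Lemma \ref{lm:broad}, \eqref{eq:regular} and (K2) give
\[
\frac{\cI\lambda^2M^2}\delta\lessapprox\beta^2\cdot\frac N{\delta^2}\cdot\frac{\delta\epsilon^6}\cI\cdot\frac1{\beta^2}=\frac{\epsilon^6}{\delta M}.
\]
Since $\lambda\gg\cI$, we get $E^6=\cI^3M^3\lessapprox\epsilon^6$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\int f\dd\mu_G=0$ and $\|f\|_{C^6}\le1$. Let $F$ be as in \eqref{eq:F}, and let $\sigma$ be as in Proposition \ref{prop:dim2}. Shifting $[T]$ by $O(R^2)$ changes the orbit average by $O(R^2/T)$. Since $d(R)u(r)d(R)^{-1}=u(R^2r)$, we obtain
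\begin{equation}\label{eq:start}
\frac1T\int_{[T]}f(u(r)x)\dd r=\int\!\!\int_0^1F(u(r)y)\dd r\dd\sigma(y)+O(W^{-1/5}).
\end{equation}

For $g\in G$ put
\[
\mathsf c(g)=([g^{-1}e_1],[g^{\mathsf T}e_1]),\qquad\pi(g)=([g^{-1}e_3],[g^{\mathsf T}e_2]).
\]
Fix a compact neighborhood $\Omega$ of $I$ with $\mathsf c(\Omega)\subset\cC$. Put $\Omega_1=u([0,1])\Omega$, and let $\Omega_2$ be a compact neighborhood of $\Omega_1$. The map $\pi$ is a submersion onto the flag variety. For $g\in\Omega$, the curve $\pi(u(r)g)$, $0\le r\le1$, is bi-Lipschitz, and consists of flags incident to $\mathsf c(g)$. Looking at the rows and columns of $g'g^{-1}$, we find an absolute $C$ such that for $g,g'\in\Omega_2$:
\begin{itemize}
\item[(a)] if the two components of $\mathsf c(g)$ and $\mathsf c(g')$ are within $\alpha$ and $\beta$ respectively, then $g'g^{-1}\in B_C(\alpha,\beta)$;
\item[(b)] if $\dist(\pi(g),\pi(g'))\le2\delta$, then $g'g^{-1}\in B_C(\bt_\delta)$.
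\end{itemize}

We now localize. For $w\in X$, define a measure on $\Omega$ by
\[
\sigma_w(B)=\int|\{g\in B:gw=y\}|\dd\sigma(y),
\]
and put $\nu_w=\mathsf c_*\sigma_w$. By unfolding, the double integral in \eqref{eq:start} equals
\begin{equation}\label{eq:local}
\frac1{\vol\Omega}\int_X\int_\Omega\int_0^1F(u(r)gw)\dd r\dd\sigma_w(g)\dd\mu_G(w).
\end{equation}
In the same way,
\[
\int_X(\sigma_w\times\sigma_w)\{g'g^{-1}\in B\}\dd\mu_G(w)\le\vol(\Omega)\cP_\sigma(B).
\]
Let $A_w$ be the least constant for which $\nu_w$ satisfies \eqref{eq:frostman}. There are $O(\log^2W)$ pairs $(\alpha,\beta)$ in that condition. So (a), Lemma \ref{lm:compare} and Proposition \ref{prop:dim2} give
\begin{equation}\label{eq:Aw}
\int A_w\dd\mu_G(w)\lessapprox W^{1/n}.
\end{equation}

Let $\mathcal Z$ be a maximal $\delta$-separated subset of $\pi(\Omega_1)$. For $z\in\mathcal Z$ put
\[
H_w(z)=\sup\{|F(gw)|:g\in\Omega_1,\ \dist(\pi(g),z)\le\delta\}\le1,
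\]
and let $N_w=1+\delta^2\sum_zH_w(z)^2$. The sets $\{g\in\Omega_2:\dist(\pi(g),z)<\delta/2\}$ are disjoint and have volume $\gg\delta^3$. On the set corresponding to $z$ we have $F^*(gw)\ge H_w(z)$, by (b). So Proposition \ref{prop:maximal} gives
\begin{equation}\label{eq:Nw}
\int N_w\dd\mu_G(w)\ll1+\delta^{-1}\|F^*\|_2^2\lessapprox1 .
\end{equation}

For each dyadic $h\in[\delta,1]$, apply Proposition \ref{prop:kakeya} to $\nu_w$ and $\cS=\{z:h/2<H_w(z)\le h\}$, with $N=4N_w/h^2$. In the sum below, the flags with $H_w(z)\le\delta$ contribute $O(\delta\nu_w(\cC))=O(\delta A_w^{1/2})$, by (K1). Hence
\[
\int_\Omega\int_0^1|F(u(r)gw)|\dd r\dd\sigma_w(g)\ll\delta\sum_{z\in\mathcal Z}H_w(z)\,\nu_w\{y\sim z\}\lessapprox\epsilon(A_wN_w)^{1/2}.
\]
By the Cauchy--Schwarz inequality, \eqref{eq:Aw} and \eqref{eq:Nw}, the quantity \eqref{eq:local} is
\[
\lessapprox\epsilon W^{1/(2n)}\ll W^{-1/54+1/(2n)}.
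\]
The theorem follows on choosing $n$ with $1/(2n)<1/54-\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
(1) Replacing $x$ by $x^\vee$ if necessary, we have a nonzero $v\in x$ with $|v|_T\le W$. For $r\in[T]$, the vector $u(r)v$ has norm at most $2W$ and first coordinate $v_1$. Fix a small neighborhood $\mathcal O$ of $I$ that injects into $X$. If $g\in\mathcal O$ and $g\Z^3\in u([T])x$, then $(gk)_1=v_1$ for some nonzero $k\in\Z^3$ with $\|k\|\ll W$. So the first row of $g$ lies on one of $O(W^3)$ affine planes.

By comparing volumes, we find a ball of radius $\asymp W^{-3}$ in $\mathcal O\Z^3$ that misses the orbit segment. A bump function $f$ on this ball has $\int f\dd\mu_G\gg W^{-24}$ and $\|f\|_{C^6}\ll W^{18}$.

(2) Fix $f\in C_c^\infty(X)$ with integral $1$. Choose $c\in(0,1/2)$ such that $f$ vanishes on all lattices that meet $\Bx(c,c,c)$. Choose a lattice $y$ with primitive vector $ce_1$ such that the plane $\{v_3=0\}$ intersects $y$ in $\Z ce_1$ and $y^\vee$ in $\{0\}$. Almost every lattice with this primitive vector will do.

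Given $V\ge1$, let $x=(I+\frac V{cT}E_{31})y$. This lattice contains $v=(c,0,V/T)$, and $|v|_T=V$. We claim that $W(x,T)\ge V$ once $T$ is large. Indeed, a vector of $x$ or $x^\vee$ with $|\cdot|_T<V$ comes from a bounded vector of $y$ or $y^\vee$ with third coordinate $O_V(1/T)$. For large $T$ that coordinate vanishes. So the vector is a multiple of $v$, and hence zero.

Now $f(u(r)x)=0$ for $0\le r\le cT/V$. The integrals of $f(u(r)x)$ over $[0,T]$ and over $[cT/V,T]$ are therefore equal. For both segments the quantity \eqref{eq:W}, taken at the midpoint, is $\gg V$. If the estimate of Theorem \ref{thm:main} holds with exponent $\kappa$, then
\[
T(1+O(V^{-\kappa}))=T(1-c/V)(1+O(V^{-\kappa})).
\]
Thus $V^{-1}\ll V^{-\kappa}$ for all $V\ge1$, which forces $\kappa\le1$.
\end{proof}

\begin{thebibliography}{LMWY25}

\bibitem[BH24]{BH} T.~B\'enard and W.~He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, preprint, 2024.

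\bibitem[BKM01]{BKM} V.~Bernik, D.~Kleinbock and G.~A.~Margulis, \emph{Khintchine-type theorems on manifolds: the convergence case for standard and multiplicative versions}, Int. Math. Res. Not. (2001), 453--486.

\bibitem[Bou91]{Bou} J.~Bourgain, \emph{Besicovitch type maximal operators and applications to Fourier analysis}, Geom. Funct. Anal. \textbf{1} (1991), 147--187.

\bibitem[BL03]{BL} J.~Bourgain and E.~Lindenstrauss, \emph{Entropy of quantum limits}, Comm. Math. Phys. \textbf{233} (2003), 153--171.

\bibitem[Cas59]{Cas} J.~W.~S.~Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.

\bibitem[DJ26]{DJ} S.~Datta and S.~Jana, \emph{Multiplicative Diophantine approximation on nondegenerate planar curves}, arXiv:2612.20652.

\bibitem[EMM98]{EMM} A.~Eskin, G.~Margulis and S.~Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. \textbf{147} (1998), 93--141.

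\bibitem[GT12]{GT} B.~Green and T.~Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. \textbf{175} (2012), 465--540.

\bibitem[HT92]{HT} R.~Howe and E.-C.~Tan, \emph{Non-abelian harmonic analysis}, Springer, 1992.

\bibitem[K{\L}T00]{KLT} N.~Katz, I.~{\L}aba and T.~Tao, \emph{An improved bound on the Minkowski dimension of Besicovitch sets in $\R^3$}, Ann. of Math. \textbf{152} (2000), 383--446.

\bibitem[KM07]{KM} D.~Kleinbock and G.~A.~Margulis, \emph{On effective equidistribution of expanding translates of certain orbits in the space of lattices}, arXiv:math/0702433.

\bibitem[KSSY21]{KSSY} D.~Kleinbock, N.~de~Saxc\'e, N.~Shah and P.~Yang, \emph{Equidistribution in the space of 3-lattices and Dirichlet-improvable vectors on planar lines}, preprint, 2021.

\bibitem[Lin25]{Lin} Z.~Lin, \emph{Polynomially effective equidistribution for certain unipotent subgroups in quotients of perfect Lie groups}, arXiv:2511.15696.

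\bibitem[LM23]{LM} E.~Lindenstrauss and A.~Mohammadi, \emph{Polynomial effective density in quotients of $\mathbb H^3$ and $\mathbb H^2\times\mathbb H^2$}, Invent. Math. \textbf{231} (2023), 1141--1237.

\bibitem[LMW22]{LMW} E.~Lindenstrauss, A.~Mohammadi and Z.~Wang, \emph{Effective equidistribution for some one parameter unipotent flows}, arXiv:2211.11099.

\bibitem[LMWY25]{LMWY} E.~Lindenstrauss, A.~Mohammadi, Z.~Wang and L.~Yang, \emph{Effective equidistribution in rank 2 homogeneous spaces and values of quadratic forms}, arXiv:2503.21064.

\bibitem[LMY26]{LMY} E.~Lindenstrauss, A.~Mohammadi and L.~Yang, \emph{Polynomially effective equidistribution for unipotent orbits in products of $\SL_2$ factors}, arXiv:2601.09983.

\bibitem[Rat91]{Ratner} M.~Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. \textbf{63} (1991), 235--280.

\bibitem[Sch98]{Sch} W.~Schlag, \emph{A geometric inequality with applications to the Kakeya problem in three dimensions}, Geom. Funct. Anal. \textbf{8} (1998), 606--625.

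\bibitem[Sog99]{Sog} C.~D.~Sogge, \emph{Concerning Nikodym-type sets in 3-dimensional curved spaces}, J. Amer. Math. Soc. \textbf{12} (1999), 1--31.

\bibitem[Str15]{Str} A.~Str\"ombergsson, \emph{An effective Ratner equidistribution result for $\SL(2,\R)\ltimes\R^2$}, Duke Math. J. \textbf{164} (2015), 843--902.

\bibitem[Ven10]{Ven} A.~Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. \textbf{172} (2010), 989--1094.

\bibitem[Xin26]{Xing} H.~Xing, \emph{Effective equidistribution of polynomial trajectories in $\SL_3(\R)/\SL_3(\Z)$}, arXiv:2610.20513.

\bibitem[Yan25]{Yang} L.~Yang, \emph{Effective version of Ratner's equidistribution theorem for $\SL(3,\R)$}, Ann. of Math. \textbf{202} (2025), 189--264; arXiv:2208.02525.

\end{thebibliography}
\end{document}
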